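\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fill}{fill}

\title{Periodic Rays in the Boundary of a Siegel Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
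\subjclass{Primary 37F10; Secondary 37F50, 30D05}

\begin{document}

\begin{abstract}
We construct a transcendental entire function with an invariant Siegel disk
$U$ such that $\partial U$ contains repelling periodic points of every period.
This answers, for entire functions, the question whether the boundary of a
Siegel disk can contain a periodic point.

In fact, $\partial U$ contains a Cantor set of curves to infinity on which the
function acts as the full shift on two symbols. In particular, it contains
infinitely many periodic rays together with their landing points, and a
hyperbolic set of positive entropy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Main Results}

On an invariant Siegel disk $U$, an entire function $f$ is conjugate to an
irrational rotation. How much of this rigid behavior is inherited by
$\partial U$? Rempe \cite{rempe} showed that, if the singular set of $f$ is
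bounded and $f$ acts on $\partial U$ as a homeomorphism, then $U$ is bounded.
He obtained a landing criterion for periodic rays by the same method. He also
pointed out that, without such a hypothesis, one could not even exclude that
$\partial U$ is the whole Julia set. The first test for behavior of this kind is
a classical question: \emph{can the boundary of a Siegel disk contain a periodic
point?}

The answer is negative whenever $\partial U$ is a Jordan curve. This is the case
for rational maps with rotation numbers of bounded type \cite{zhang}, and for
fixed Siegel disks of quadratic polynomials \cite{quadratic}. By work of
P\'erez-Marco \cite{perezmarco}, it is negative if $U$ is bounded and $f$ is
univalent near the filled closure of $U$. Rogers \cite{rogers} proved that a
polynomial example would have an indecomposable boundary. For transcendental
entire functions, Jov\'e and Fagella \cite[Corollary B]{jovefagella} showed that
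the answer is negative when $\infty$ is accessible from $U$. This covers the
exponential Siegel disks of bounded type, by a theorem of Fu, Yang and Zhang
\cite{fyz}, and also the disks with arbitrary irrational rotation number
constructed by Geyer \cite[Theorem 1.1]{geyer}.

We show that the answer for entire functions in general is positive, in a strong
sense. Let $\Sigma$ be the space of sequences $s=s_0s_1\dots$ with
$s_j\in\{1,2\}$, and let $\sigma\colon\Sigma\to\Sigma$ be the shift.

\begin{mainthm}[A Cantor set of rays in a Siegel boundary]\label{thm:main}
There are a transcendental entire function $f$, an invariant Siegel disk $U$ of
$f$ and a proper continuous injection $g\colon\Sigma\times[0,\infty)\to\C$ such
that
\[
 g(s,t)\in\partial U,\qquad f(g(s,t))=g(\sigma s,100\,t),\qquad
 |f'(g(s,t))|\geq 50
\]
for all $s$ and $t$. The rotation number of $U$ can be chosen in any given
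nonempty open interval.
\end{mainthm}

As in \cite{rempe}, a \emph{periodic ray} is a curve $\gamma\colon\R\to\C$ that
tends to $\infty$ as $t\to+\infty$ and satisfies $f^n(\gamma(t))=\gamma(t+1)$ for
some $n\geq1$. It \emph{lands} if it converges as $t\to-\infty$. If
$\sigma^ns=s$, then $t\mapsto g(s,100^{nt})$ is such a ray, and it lands at
$g(s,0)$. So we obtain the following.

\begin{maincor}[Periodic points and periodic rays]
For the function of Theorem \ref{thm:main}, $\partial U$ contains repelling
periodic points of every period, together with periodic rays that land at them.
It also contains a hyperbolic Cantor set on which $f$ is two-to-one and has
topological entropy $\log 2$.
\end{maincor}

\begin{remark}
The disk $U$ is unbounded, and $\infty$ is not accessible from $U$ by the result
of Jov\'e and Fagella. Our rotation numbers are extremely well approximated by
rationals, and we have no control over the singular values of $f$. So the theorem
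says nothing about polynomials or about functions with bounded singular set.
Neither do we decide whether $\partial U$ can be the whole Julia set of an entire
function.
\end{remark}

\subsection*{Idea and Structure of the Proof}

We obtain $f$ as a limit of partially defined holomorphic maps, each of which
acts on a disk as a rotation of finite order. All these maps have two contracting
inverse branches $\Psi_1$ and $\Psi_2$, which generate the rays. A critical point
of local degree three joins these two branches to the inverse of the rotation.

Suppose that a thin protrusion of the disk runs around the critical value and
then passes a point $e$. Its predecessor under the rotation changes sheets at the
critical point, and hence passes $\Psi_1(e)$ or $\Psi_2(e)$. If we can repeat
this indefinitely, then the disks accumulate on all the rays.

The difficulty is that the protrusion must belong to a periodic cycle of disjoint
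protrusions. So its forward images must eventually reach a place where the map
can still be redefined. Because of the maximum principle, an arc that leaves the
region where the map is already fixed, and then returns to it, is not such a
place. We therefore carry along an arc to the critical value, the \emph{tether},
whose forward images are under control. At each stage we first make the disk very
crooked, and then perturb the rotation number. This allows us to prolong the
tether past $e$ in such a way that its images slowly slide out of the fixed
region.

Changing a rational rotation number after making the invariant disk crooked is
the method of Anosov and Katok \cite{anosovkatok}. It was used for rotation
domains by Herman \cite{herman} and Ch\'eritat \cite{cheritat}. From Geyer
\cite{geyer} we take the idea of stopping orbits in quasiconformal surgery (Lemma
\ref{lem:straighten}), its use for changing rotation numbers, and the device of
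leading thin protrusions along the boundary of the disk. The new ingredients are
the change of sheets and the renewal of the tether.

Section \ref{sec:tools} contains the analytic tools. Section \ref{sec:config}
describes one stage of the construction, and Section \ref{sec:step} passes from
one stage to the next. We take the limit in Section \ref{sec:limit}. Appendix
\ref{app} proves two facts from plane topology.

\subsection*{Notation}

We write $\D_r(z)$ for an open round disk, and $\D=\D_1(0)$. The \emph{fill} of a
closed set $K\subset\C$, written $\Fill(K)$, is the union of $K$ and its bounded
complementary components. \emph{Trees} are finite topological trees in the plane.
A \emph{tripod} is a tree consisting of three arcs, its \emph{legs}, with a
common endpoint. \emph{Words} are finite strings in the letters $1$ and $2$, and
$|w|$ is the length of a word $w$.

\section{Approximation and Surgery}\label{sec:tools}

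\subsection*{Two Half-Strips}

Set $V:=\{\re z>0,\ |\im z|<20\}$ and
\[ L_1(z):=100(z-10-i),\qquad L_2(z):=100(z-10+i). \]
For $40\leq r\leq50$, the sets
$S_a(r):=L_a^{-1}(\{\re z\geq-r,\ |\im z|\leq r\})$ are two disjoint closed
half-strips in $V$. We denote their union by $S(r)$.

Suppose that $F$ is holomorphic with $|F-L_a|\leq1$ on $S_a(40)$. If
$\dist(z,V)<10$, then by Rouch\'e's theorem $z$ has exactly one preimage
$\Psi_a(z)$ in $\D_{1/50}(L_a^{-1}(z))$. Using Cauchy's estimate, we see that
\begin{equation}\label{eqn:Psi}
 |\Psi_a-L_a^{-1}|\leq\tfrac1{100}\ \text{ and }\ |\Psi_a'|\leq\tfrac1{50}
 \ \text{ on }V,\qquad \Psi_a(V)\subset S_a(40)\subset V.
\end{equation}
For a word $w=a_1\dots a_n$, we set
$\Psi_w:=\Psi_{a_1}\circ\dots\circ\Psi_{a_n}$.

A set $K$ is \emph{admissible} if $K=\Fill(K)$ and $K$ is the union of a compact
set and $S(r)$, for some $r>40$. A map $F$ is \emph{admissible on $K$} if it is
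holomorphic near $K$ and $\sup_{S_a(r)}|F-L_a|<1$ for $a=1,2$. Each surgery below
requires us to decrease $r$ by an arbitrarily small amount. We do so without
further mention, and write $S$ for the current set $S(r)$. By Lemma
\ref{lem:fill}, we can always enlarge $K$ so that a given compact part of it
comes to lie in the interior.

The complement of an admissible set in the sphere is connected, and locally
connected at $\infty$. So Arakelyan's theorem \cite[Chapter IV]{gaier} applies:
\emph{every function holomorphic near an admissible set $K$ is a uniform limit on
$K$ of entire functions.}

\subsection*{Sheets}

We will have to continue the branches $\Psi_w$ along sets that leave $V$.

\begin{defn}[Sheets and principal points]
Let $F$ be admissible on $K$, and let $Y\subset\C$ be a continuum. A
\emph{system of sheets} over $Y$ consists of continuous maps
$\psi_w\colon Y\to K$, one for each nonempty word $w$, with the following
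properties. (We let $\psi_w=\id$ for the empty word.)
\begin{enumerate}
\item $F\circ\psi_{aw}=\psi_w$, and $F$ is locally injective at each point of
 $\psi_{aw}(Y)$.
\item There is $n_0$ such that $\psi_w(Y)\subset V$ and
 $\psi_{aw}=\Psi_a\circ\psi_w$ for $|w|\geq n_0$.
\end{enumerate}
A point $y\in Y\cap V$ is \emph{principal} if $\psi_w(y)=\Psi_w(y)$ for all $w$.
\end{defn}

\begin{obs}[Stability of sheets]\label{obs:sheets}
All sheets extend holomorphically to a common neighborhood of $Y$, in which the
principal points form an open set. Let $\M$ be a compact subset of this
neighborhood. Then all but finitely many of the sets $\psi_w(\M)$ lie in $S$. Any
holomorphic map that is sufficiently close to $F$ on $S$ and near the sets
$\psi_w(\M)$, $|w|\geq1$, has nearby sheets over $\M$, for which a given compact
set of principal points remains principal.
\end{obs}

\begin{proof}
Only the finitely many words with $|w|\leq n_0$ need to be considered. The map
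$F$ is injective on the compact set $\psi_{aw}(Y)$ and locally injective along
it, so $F$ is univalent near this set. The corresponding inverse branch persists
under perturbation. Two inverse branches that are sufficiently close at a point
agree near it.
\end{proof}

We use the same definition for quasiregular maps. Conjugation by a homeomorphism
that is uniformly close to the identity preserves sheets over $Y$ and any given
finite set of principal points, by the uniqueness in the definition of $\Psi_a$.

\subsection*{Surgery}

The following is \cite[Lemma 2.1]{geyer}, together with a bound for the support
of the dilatation.

\begin{lem}[Straightening]\label{lem:straighten}
Let $B=\D_R(0)$ with $R\geq100$, and let $\Omega\subset B\cup S$ be open. Let
$Q\colon\Omega\to\C$ be $\Lambda_1$-quasiregular and nowhere locally constant,
with $|Q-L_a|<1$ on $S_a\cap\Omega$. Let $N\subset\Omega\cap B$ be an open set
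with $Q(N)=N$ that carries an invariant conformal structure of dilatation at most
$\Lambda_0$. Suppose that every point near which $Q$ is not holomorphic lies in
$B$, and enters $N$ or leaves $\Omega$ within $M$ steps.

Then there is a $\Lambda_0\Lambda_1^M$-quasiconformal map $\phi\colon\C\to\C$,
which straightens the given structure on $N$, such that
$\phi\circ Q\circ\phi^{-1}$ is holomorphic on $\phi(\Omega)$. For fixed $R$, we
have $\sup_{\C}|\phi-\id|\to0$ as $\Lambda_0\Lambda_1^M\to1$.
\end{lem}

\begin{proof}
Stop each orbit when it enters $N$ or leaves $\Omega$, and pull back the given
structure or the standard one, respectively. Use the standard structure along
orbits that never stop. The result is invariant on $\Omega$, and its dilatation
is at most $\Lambda_0\Lambda_1^M$. It is standard outside $B$, because
$|Q(z)|>|z|$ on $\Omega\setminus B$. Let $\phi$ be its integrating map with
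$\phi(z)=z+o(1)$ at $\infty$. The last claim follows from the compactness of
quasiconformal maps with this normalization.
\end{proof}

If $K\subset\Omega$ is admissible and $K_0\subset K$ is compact, then, with a
slightly smaller $r$, the admissible set $\Fill(S\cup\phi(K_0))$ is contained in
$\phi(K)$. This is how we transport admissible sets under straightening.

\begin{lem}[Extension along arcs]\label{lem:arcs}
Let $F$ be holomorphic near a closed set $K$. Let $\gamma$ be a smooth arc that
meets $K$ at most in its endpoints, and let $Q\colon\gamma\to\C$ be a smooth
immersion that agrees with $F$ near $K$. Then $Q$ extends smoothly to a
neighborhood of $K\cup\gamma$, such that $Q=F$ near $K$ and such that
$\bar\partial Q=0$ and $\partial Q\neq0$ on $\gamma$. In particular, the
dilatation of $Q$ is arbitrarily close to $1$ in small neighborhoods of
$K\cup\gamma$.
\end{lem}

\begin{proof}
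Put $u:=Q\circ\gamma$, and send $\gamma(t)+is\gamma'(t)$ to $u(t)+isu'(t)$ for
small real $s$. Along $\gamma$, the differential of this map is multiplication by
$u'/\gamma'$. On the part of $\gamma$ near $K$, the map agrees with $F$ to first
order. So we can interpolate there with a cutoff function, without changing the
differential along $\gamma$.
\end{proof}

\begin{lem}[Changing the rotation number]\label{lem:rotate}
Let $F$ be admissible on $K$. Let $h$ be conformal near $\cl\D$, with
$h(\cl\D)\subset K$ and $F(h(\zeta))=h(e^{2\pi ip/q}\zeta)$. Let
$c\in K\setminus h(\cl\D)$ be a point at which $F$ has local degree three. Let
$\Delta$ be an open disk centered on $h(\partial\D)$ whose closure avoids
$S\cup\{c\}$. Let $B$ be a bounded set, and let $\delta>0$.

Then, for every sufficiently small real $\eps\neq0$, there are a map $h_1$,
conformal near $\cl\D$, and a map $F_1$, holomorphic near
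$((B\cup K)\setminus\Delta)\cup h_1(\cl\D)$, such that
\[ F_1(h_1(\zeta))=h_1(e^{2\pi i(p/q+\eps)}\zeta). \]
Moreover, $|h_1-h|<\delta$ on $\cl\D$, $|F_1-F|<\delta$ on $K\setminus\Delta$,
and $F_1$ has local degree three at a point of $\D_\delta(c)$.
\end{lem}

\begin{proof}
Let $\hat K$ be an admissible set in the domain of $F$ that contains a
neighborhood of the compact part of $K$, including $h(\cl\D)$ and $c$. We may
assume that $B$ is a large disk about $0$ containing $\hat K\setminus S$ and
$h(\cl\D)$. Choose $1<\rho_1<\rho_2<\rho_3<\rho_4$ so close to $1$ that $h$
conjugates the rotation to $F$ near $\{|\zeta|\leq\rho_4\}$, that
$W:=h(\{|\zeta|\leq\rho_4\})$ lies in $(\hat K\cap B)\setminus\{c\}$, and that
$\Delta$ contains a closed box
\[ J=h(\{\rho_1\leq|\zeta|\leq\rho_3,\ \arg\zeta\in I\}), \]
where $I$ is a nondegenerate interval.

Put $\lambda:=e^{2\pi i(p/q+\eps)}$ and $G:=h\circ(\lambda h^{-1})$. On $W$ we
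have $G=F+\eps X+O(\eps^2)$, where $X$ is holomorphic and independent of $\eps$.
Let $\kappa>0$ be small. By Runge's theorem, there is a polynomial $P_0$ such
that
\[ u(z):=(z-c)^3e^{-z}P_0(z) \]
satisfies $|u-X|<\kappa$ on $W$. Note that $u$ is bounded on $\hat K$. Now let
$\eps$ be small, depending on $\kappa$ and $u$. There is an entire function $P$
with $|P-F|<\eps^2$ on $\hat K$ that has the same $2$-jet as $F$ at $c$. (Apply
Arakelyan's theorem with a much smaller error, and add $e^{-z}$ times a small
quadratic polynomial.) Then
\[ |P+\eps u-G|\leq2\kappa|\eps|\quad\text{on }W. \]
Let $\chi$ be a fixed smooth cutoff function that equals $1$ on
$h(\D_{\rho_1}(0))$ and vanishes outside $h(\D_{\rho_2}(0))$. Define
\[ Q:=\chi G+(1-\chi)(P+\eps u). \]

In the following, $C$ denotes constants that are independent of $\kappa$ and
$\eps$. The dilatation of $Q$ is at most $1+C\kappa|\eps|$, and
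\[
 |h^{-1}(Q(h(\zeta)))-\lambda\zeta|\leq C\kappa|\eps|
 \quad\text{for }|\zeta|\leq\rho_3.
\]
Since $\lambda^q=e^{2\pi iq\eps}$, every orbit of the rotation
$\zeta\mapsto\lambda\zeta$ has an argument in the middle third of $I$ within
$M\leq C/|\eps|$ steps. Consider a point of
$h(\{\rho_1\leq|\zeta|\leq\rho_2\})$. In the coordinate $\zeta$, its orbit under
$Q$ deviates from its orbit under the rotation by at most $C\kappa$ during this
time. So, if $\kappa$ is small, it enters $N:=h(\D_{\rho_1}(0))$ or $J$ within
$M$ steps.

We apply Lemma \ref{lem:straighten} to
$\Omega:=(B\cup\operatorname{int}S)\setminus J$, with the standard structure on
$N$. The dilatation of $\phi$ is at most
$(1+C\kappa|\eps|)^M\leq e^{C\kappa}$, and $\phi$ is conformal on $N$. Hence
$F_1:=\phi\circ Q\circ\phi^{-1}$ and $h_1:=\phi\circ h$ have the required
properties, provided that first $\kappa$ and then $\eps$ were chosen small
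enough.
\end{proof}

\section{Configurations}\label{sec:config}

\begin{defn}[Configurations]\label{defn:config}
A \emph{configuration} consists of a map $F$, admissible on a set $K$, and the
following data.
\begin{enumerate}
\item[(C1)] \emph{The rotation.} There is a simply connected domain $N$ on which
 $F$ is conformally conjugate to the rotation of $\D$ by $p/q$, where $q\geq3$
 and $\gcd(p,q)=1$. An invariant continuum $A\subset N\cap K$ is given. It
 consists of an invariant closed Jordan disk $D$ around the center of the
 rotation and a cycle of $q$ disjoint trees, each meeting $D$ in one point. An
 orbit $x_0\mapsto\dots\mapsto x_{q-1}\mapsto x_0$ of endpoints of these trees,
 outside $D$, is distinguished. We call these points the \emph{marks}.

\item[(C2)] \emph{The tether.} There are a tripod $\tau_0$ and arcs
 $\tau_1,\dots,\tau_m$, where $2\leq m<q$. They are pairwise disjoint, and
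 $\tau_j$ meets $A$ exactly in its endpoint $x_j$. The other two endpoints of
 $\tau_0$ are $\Psi_1(x_1)$ and $\Psi_2(x_1)$. The sets
 $\tau_0,\dots,\tau_{m-1}$ lie in $K$. The only critical point on them is the
 vertex $c$ of $\tau_0$, which has local degree three. The map $F$ takes each leg
 of $\tau_0$ homeomorphically onto $\tau_1$, and $\tau_j$ homeomorphically onto
 $\tau_{j+1}$ for $1\leq j<m$. So the \emph{tether} $\tau_1$ runs from $x_1$ to
 $v:=F(c)$.

\item[(C3)] \emph{The sheets.} There is a system of sheets over
 \[ Y:=A\cup\tau_0\cup\tau_2\cup\dots\cup\tau_m. \]
 A finite set $E\subset A\setminus D$ containing the marks is given. The points
 of $E$ and the endpoints of $\tau_0$ are principal.

\item[(C4)] \emph{The exits.} There are pairwise disjoint injective curves
 $\eta_j\subset V$ from $x_j$ to $\infty$, for $0\leq j<q$. They have positive
 distance from $S\cup\partial V$ and meet $Y\cup\tau_1$ only in the marks. Their
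 germs at the marks are permuted by $F$. The exits and $\tau_m$ are disjoint from
 $S$ and from all sets $\psi_w(Y)$ with $|w|\geq1$.
\end{enumerate}
\end{defn}

The last condition is what allows us to redefine the map along the exits and
along $\tau_m$.

Orient $\tau_1$ towards $v$. We say that the exits lie \emph{on the left} if,
turning around $x_1$ from the left side of $\tau_1$, we meet $\eta_1$ before $A$.
Otherwise they lie \emph{on the right}. Start at $x_0$ and walk alongside the
tripod, on the side where the exits lie. After passing $c$, we follow a leg that
ends at $\Psi_a(x_1)$ for some $a\in\{1,2\}$. We call $a$ the \emph{letter} of
the configuration. Walking on the other side would give the other letter.

\begin{lem}[The first configuration]\label{lem:initial}
For every reduced fraction $p/q$ with $q\geq3$, there is a configuration with
rotation number $p/q$.
\end{lem}

\begin{proof}
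Let $z_0:=5+10i$, $N:=\D_3(z_0)$, $c:=8$ and $v:=-60+10i$. Define $Q$ to be $L_a$
near $S_a(50)$, the rotation by $p/q$ about $z_0$ near $\cl N$, and
$v+(z-c)^3$ near $\cl{\D_{1/2}(c)}$. Let $D:=\cl{\D_1(z_0)}$. The marks are the
orbit of $x_1:=z_0-2$, and the trees are the radial segments joining them to $D$.

Let $\tau_1$ be the horizontal segment from $x_1$ to $v$. Let $\tau_2$ be the
radial segment of length $2$ that points outwards from $x_2$. The legs of
$\tau_0$ begin with the radial segment from $x_0$ to a point just outside $N$,
and with the segments $L_a^{-1}(\tau_1)$ up to points just outside $S_a$. We
continue them smoothly and disjointly in $V$, avoiding the sets already drawn, so
that they arrive at $c$ along the three preimages of $\tau_1$ under
$v+(z-c)^3$.

Extend $Q$ so that it maps the remaining part of each leg, and of $\tau_1$,
diffeomorphically onto the corresponding part of $\tau_1$ and $\tau_2$,
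respectively. Then extend it to thin neighborhoods by Lemma \ref{lem:arcs}. A
point at which $Q$ is not holomorphic is mapped close to $\tau_2$ within two
steps. There it lies either in the disk on which $Q$ is a rotation, or outside
the domain of $Q$. So Lemma \ref{lem:straighten} conjugates $Q$ to a holomorphic
map, by a homeomorphism arbitrarily close to the identity. It therefore suffices
to check the remaining conditions for $Q$.

The set $K:=S\cup\cl N\cup\tau_0\cup\tau_1$ is admissible. Since $Y\subset V$, we
can take $\psi_w:=\Psi_w$, and let $E$ be the set of marks. The set
$S\cup Y\cup\tau_1$ is contractible and meets $\partial V$ in just one point, so
every component of its complement in $V$ is unbounded. Hence we can draw the
exits.
\end{proof}

The next proposition is the heart of the paper. We mark the data of the new
configuration by a superscript $+$.

\begin{prop}[The inductive step]\label{prop:step}
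Consider a configuration with letter $a_0$. Let $C$ be a compact set disjoint
from $\tau_m$ and from the exits, and let $\delta,R>0$. Then there is a
configuration with the other letter that has the following properties.
\begin{enumerate}
\item[(a)] $q^+>R$ and $|p^+/q^+-p/q|=1/(qq^+)$.
\item[(b)] $C\subset K^+$, and $|F^+-F|<\delta$ on $(C\cap K)\cup S(40)$.
\item[(c)] $D\subset D^+$, the centers differ by less than $\delta$, and every
 point of $E$ is within $\delta$ of $D^+$.
\item[(d)] Every point of $E\cup\Psi_{a_0}(E)$ is within $\delta$ of $E^+$.
\item[(e)] The new exits lie in $\{\re z>R\}$, and $\tau^+_{m^+}$ lies in the
 $\delta$-neighborhood of the old exits.
\item[(f)] Every new mark is joined to an old mark by a curve in $V$ that lies in
 the $1$-neighborhood of $E^+$.
\end{enumerate}
\end{prop}

\section{The Inductive Step}\label{sec:step}

In this section we prove Proposition \ref{prop:step}.

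Choose a small compact neighborhood $\M$ of $Y$ to which the sheets extend. Let
$Z$ be the union of $S$, a small compact neighborhood of $C$, and the sets
$\psi_w(\M)$ with $|w|\geq1$. This is the union of $S$ and a compact set. By
(C4), we can assume that $Z$ is disjoint from $\tau_m$ and from the exits. Enlarge
$K$ so that it contains neighborhoods of $A$, of $\tau_0,\dots,\tau_{m-1}$ and of
these sets $\psi_w(\M)$.

We may assume that $\delta<1/4$, and that $\delta$ is so small that the following
hold. The closed disks of radius $\delta$ about the points of $E$ and about the
endpoints of $\tau_0$ lie in $V\cap\operatorname{int}\M$ and consist of principal
points. Those about the marks are disjoint from $Z$. We write
$O_j:=\D_{\delta/2}(x_j)$.

\subsection*{A Crooked Disk}

By Lemma \ref{lem:thread}, there is an invariant closed disk $\tilde D$ with
analytic boundary, in an arbitrarily small neighborhood of $A$, that contains $D$
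in its interior. After changing the $\tau_j$ and $\eta_j$ near the marks, they
begin on $\partial\tilde D$ and otherwise lie outside $\tilde D$. (Whenever we
change $\tau_1$, we let $\tau_0$ and $\tau_2,\dots,\tau_m$ be the corresponding
preimage and images.)

The Riemann map of $\tilde D$ extends across the boundary. It provides
logarithmic coordinates $(\theta,t)\in\R/\Z\times(-\infty,4b]$, for small $b>0$,
in which $\tilde D$ is $\{t\leq0\}$ and $F$ is a translation in $\theta$. We
picture $\theta$ as increasing to the right and $t$ as increasing upwards. We
choose the direction of $\theta$ so that the exits lie on the left in this
picture, and from now on left and right refer to the picture. Replacing $p$ by
$-p$ if necessary, $F$ is $\theta\mapsto\theta+p/q$.

Make the $\tau_j$ and $\eta_j$ smooth, and vertical near $\partial\tilde D$. Then
choose $b$ small. By Lemma \ref{lem:thread}, we obtain the following.
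\begin{itemize}
\item The collar $\{0\leq t\leq4b\}$ lies in the interior of $\M\cap K$. It meets
 $\tau_j$ in the vertical segment over $jp/q$, and $\eta_j$ in the vertical
 segment over $jp/q-\theta_*$, where $0<\theta_*<1/q$. The rectangle between
 these two values of $\theta$ lies in $O_j$.
\item For each $e\in E$, there is $\theta\in(p/q,(p+1)/q)$ such that the vertical
 segment of the collar over $\theta$ lies in $\D_{\delta/4}(e)$.
\end{itemize}

\subsection*{A New Rotation Number}

Let $k$ be a large integer with $kp\equiv-1\pmod q$, and put
\[ \eps:=\frac1{kq},\qquad\beta:=\frac pq+\eps=\frac{(kp+1)/q}{k}. \]
The last fraction is in lowest terms. We apply Lemma \ref{lem:rotate} to the disk
$\{t\leq4b\}$, so that the translation becomes $\theta\mapsto\theta+\beta$. For
$\Delta$ we take a small disk about the point where $\eta_0$ leaves the collar,
at positive distance from $Z$, from the $\tau_j$ and from $\{t\leq3b\}$. For $B$
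we take a large disk about $0$ that contains $\M$ and $(K\cup Z)\setminus S$.

The perturbation is arbitrarily small if $k$ is large. From now on $F$,
$\tilde D$, the coordinates, the sheets and $Z$ refer to the perturbed map; see
Observation \ref{obs:sheets}. We move the two ends of $\tau_1$ slightly, so that
it ends at the new critical value and meets $\{t\leq3b\}$ in the vertical segment
over $\beta$. The mapping and disjointness properties in (C2) persist. Indeed,
$F$ is univalent near each of $\tau_1,\dots,\tau_{m-1}$, and near $\tau_0$ it is
a branched covering of degree three with a single critical point. For
$0\leq j\leq m$, the set $\tau_j$ now meets $\{t\leq3b\}$ in the vertical segment
over $j\beta$. We discard the parts of the exits below height $2b$.

\subsection*{Ramps and Tails}

For $0\leq j<k$, put
\[ \theta_j:=j\beta=jp/q+j\eps. \]
These are the multiples of $1/k=q\eps$. Call the intervals $[l/q,(l+1)/q)$
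\emph{sectors}. Since $k\eps=1/q$, the point $\theta_j$ lies in the sector that
begins at $jp/q$. Since $m<q$, each of $\theta_0,\dots,\theta_m$ is the leftmost
of these points in its sector.

We attach three arcs to each point $y_j:=(\theta_j,b\eps)$.
\begin{itemize}
\item The \emph{stalk} is $\nu_j:=\{\theta_j\}\times[0,b\eps]$.
\item The \emph{ramp} is
 \[
  \lambda_j:=\{(\theta_j+s,\,b(\eps+s))\colon 0\leq s\leq(k-j-\tfrac12)\eps\}.
 \]
 For $j\leq k-2$, we let $\lambda_j^0$ be its part with
 $s\leq(k-j-\frac74)\eps$.
\item The \emph{head} $\mu_j$ is $\{\theta_j\}\times[b\eps,2b\eps]$ if $j>m$. If
 $1\leq j\leq m$, it is the part of $\tau_j$ from $y_j$ onwards. The head $\mu_0$
 is the part of $\tau_0$ from $y_0$ to $c$.
\end{itemize}

Each ramp stays below height $b$, and ends at distance $\eps/2$ from the right
end of its sector. The ramps are parallel. A ramp can pass over another point
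$\theta_l$ only if $l>m$, and then its height there is at least
$b(\eps+q\eps)\geq4b\eps$. So the $k$ trees $\nu_j\cup\lambda_j\cup\mu_j$ are
pairwise disjoint. For $j\leq k-2$, the map $F$ takes $\nu_j$ to $\nu_{j+1}$, and
$\lambda_j^0$ to a proper initial part of $\lambda_{j+1}$. It takes $\mu_j$ to
$\mu_{j+1}$, except when $j=m$. If $k$ is large, then
\begin{equation}\label{eqn:ramp}
 \text{$\lambda_1$ meets $\D_{\delta/4}(e)$ for every $e\in E$.}
\end{equation}

In each sector, the ramps end on a common vertical segment. We continue them by
smooth disjoint curves to $\infty$, the \emph{tails}. These turn upwards before
the end of the sector, rise to height about $2b$, run left to the exit that
begins there, and then follow this exit closely. We choose them in
$V\setminus Z$, at positive distance from $S\cup\partial V$ and within $\delta/2$
of the original exits. Apart from their initial points, they avoid $\tilde D$,
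the $\tau_l$ and all stalks, ramps and heads. Let $\Gamma_j$ be the union of
$\mu_j$, $\lambda_j$ and the tail of $\lambda_j$.

We will keep the map $F$ on the admissible set
\[
 K_1:=\Fill\Bigl(Z\cup\tilde D\cup\bigcup_{j<m}\tau_j\cup
  \bigcup_{j\leq k-2}(\nu_j\cup\lambda_j^0)\cup\bigcup_{m<j\leq k-2}\mu_j\Bigr).
\]

\begin{claim}
The following sets are disjoint from $K_1$:
\begin{enumerate}
\item $\lambda_j\setminus\lambda_j^0$ together with its tail, for $j\leq k-2$;
\item $(\Gamma_{k-1}\cup\nu_{k-1})\setminus\tilde D$;
\item $\mu_m\setminus\{y_m\}$;
\item $\Delta$.
\end{enumerate}
\end{claim}

\begin{proof}
It suffices to place each set in an unbounded connected set that avoids the union
being filled. The sets in (1) and (2) are themselves unbounded and connected.
Apart from the tails, they lie over the last $2\eps$ of a sector, so they lie in
some $O_l$ and avoid $Z$. They avoid the rest of the union by construction. The
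set in (3) avoids $Z$ because $\tau_m$ does. We add to it the exit $\eta_m$ and
the horizontal segment at height $2b$ that leads to this exit. To $\Delta$ we add
$\eta_0$.
\end{proof}

In particular, $K_1\subset(B\cup S)\setminus\Delta$, so $F$ is admissible on
$K_1$.

\subsection*{The New Tether}

Cut each $\Gamma_j$ at a point of its tail beyond which the tail stays in
$\{\re z>R+1\}$, and let $\gamma_j$ be the compact piece. Let $Q:=F$ near $K_1$.
For $j\leq k-2$, extend $Q$ as a diffeomorphism from the part of $\gamma_j$
beyond $\lambda_j^0$ to the part of $\gamma_{j+1}$ beyond $F(\lambda_j^0)$. Also
extend it as a diffeomorphism from $\mu_m$ to $\mu_{m+1}$. By the claim and Lemma
\ref{lem:arcs}, we obtain a smooth map $Q$ near
\[ K_2:=K_1\cup\gamma_0\cup\dots\cup\gamma_{k-2}. \]
This set is admissible by Lemma \ref{lem:fill}. For $j\leq k-2$, the map $Q$
takes $\gamma_j\cup\nu_j$ homeomorphically onto $\gamma_{j+1}\cup\nu_{j+1}$, and
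it is a local diffeomorphism there, except at $c$.

Choose an interior point $x_0^+$ of $\gamma_0$, and set $x_j^+:=Q^j(x_0^+)$ for
$j<k$. We take $x_0^+$ so close to the cut that each $x_j^+$ lies on its tail,
and the unbounded part $\eta_j^+$ of $\Gamma_j$ that begins at $x_j^+$ lies in
$\{\re z>R+\frac12\}$. For $1\leq j\leq m^+:=k-1$, let $\tau_j^+$ be the bounded
part of $\Gamma_j$ that begins at $x_j^+$.

So the new tether $\tau_1^+$ runs from $x_1^+$ back along its tail and along
$\lambda_1$, and then along $\mu_1$ to $v$. It has three lifts under $Q$ that end
at $c$. One lies in $\gamma_0$. For $a=1,2$, there is another one, which consists
of
\begin{itemize}
\item the image under $\Psi_a$ of the part of $\tau_1^+$ on the tail,
\item the arc $\psi_a(\lambda_1)$, and
\item the part of the $a$-th old leg that is mapped to $\mu_1$.
\end{itemize}
These pieces fit together because both ends of $\lambda_1$ are principal, and
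they lie in $K_1$. Two of the lifts can meet only at $c$, as $Q$ is locally
injective along them elsewhere. So they form a tripod $\tau_0^+$, with endpoints
$x_0^+$, $\Psi_1(x_1^+)$ and $\Psi_2(x_1^+)$. A neighborhood of $\tau_0^+$ is
mapped by $Q$ onto a neighborhood of $\tau_1^+$ as a branched covering of degree
three.

The tripod is disjoint from $\tilde D$ and from $\gamma_j\cup\nu_j$ for
$1\leq j\leq k-2$, because the images of these sets avoid $\tau_1^+$. It lies in
$K_1\cup\gamma_0$. So, by the claim, it is also disjoint from
$\gamma_{k-1}\cup\nu_{k-1}$, and it meets the new exits only in $x_0^+$.

Next we define sheets for $Q$ over
\[
 Y^*:=\tilde D\cup\tau_0^+\cup\bigcup_{j<k}\nu_j\cup\bigcup_{2\leq j<k}\gamma_j.
\]
On $\tilde D$, on the stalks, ramps and heads, and on the old legs, we use the
given sheets over $\M$. On the tails we use $\Psi_w$. This rule also defines
$\psi_w$ on $\lambda_1$ and its tail. On the two new pieces of the leg ending at
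$\Psi_a(x_1^+)$, we then set
\begin{equation}\label{eqn:legs}
 \psi_w:=\psi_{wa}\circ F.
\end{equation}
The different definitions meet only at principal points, where they agree. As in
Observation \ref{obs:sheets}, these sheets extend to a neighborhood $\M^*$ of
$Y^*$. If $\M^*$ is small, then all their values lie in $Z$, where $Q=F$.

\subsection*{The Hook}

Fix a small neighborhood $\Omega_0$ of $K_2$, with three properties. The
dilatation of $Q$ on $\Omega_0$ is very close to $1$. The closure of $\Omega_0$
avoids some neighborhood $O$ of $\gamma_{k-1}$. Finally, every point of
$\Omega_0$ near which $Q$ is not holomorphic leaves $\Omega_0$ within $k$ steps.
The last property can be achieved because such points are close to some
$\gamma_j$, so their orbits reach $O$ unless they leave $\Omega_0$ earlier.

Let $K_3$ be the fill of the union of $K_2$ and a small compact neighborhood of
$\tau_0^+\cup\gamma_1\cup\dots\cup\gamma_{k-2}$. By Lemma \ref{lem:fill}, we can
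assume that $K_3\subset\Omega_0$. As in the claim, we can also assume that $K_3$
meets $\Gamma_{k-1}\cup\nu_{k-1}$ only in the foot of the stalk.

Now choose an arc $H$, the \emph{hook}, extremely close to $\tau_1^+$. It begins
at $x_1^+$, runs along the left side of $\tau_1^+$, turns around $v$, and returns
along the right side, stopping shortly before $x_1^+$. It meets $\Gamma_1$ only
in $x_1^+$. The outgoing strand passes below the ramp $\lambda_1$ and then to the
left of $\mu_1$. So it crosses the stalk $\nu_1$, and we let it do so exactly
once. Let $T_1$ be the tree formed by $H$ and the part of $\nu_1$ below this
crossing, and put
\[ T_j:=Q^{j-1}(T_1)\qquad(1\leq j\leq k-1). \]

The hook has three disjoint lifts near $\tau_0^+$. The lift that begins at
$x_0^+$ crosses $\nu_0$. Together with the lower part of $\nu_0$, it forms a tree
$T_0$ that is mapped homeomorphically onto $T_1$. By the definition of the
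letter,
\begin{equation}\label{eqn:hook}
 \text{the returning strand of $T_0$ follows the leg that ends at
 $\Psi_{a_0}(x_1^+)$.}
\end{equation}

If $H$ is close enough to $\tau_1^+$, then the trees $T_0,\dots,T_{k-1}$ are
pairwise disjoint, and each meets $\tilde D$ in one point. The set
\[ A^+:=\tilde D\cup T_0\cup\dots\cup T_{k-1} \]
meets $\tau_j^+$ and $\eta_j^+$ only in $x_j^+$, which is an endpoint of $T_j$.
The three lifts of $H$ lie in $K_3\cap\M^*$. Moreover, $T_j\subset K_3$ for
$j\neq k-1$, and $T_j\subset\M^*$ for $j\neq1$. Apart from its stalk, $T_{k-1}$
lies in $O$. So it meets $K_3$ in just one point, and $K_4:=K_3\cup T_{k-1}$ is
admissible.

It remains to close the cycle. The map $Q^{k-1}$ is a diffeomorphism from a
neighborhood of $T_0$ to a neighborhood of $T_{k-1}$. We \emph{define} $Q$ near
$T_{k-1}$ to be its inverse. Near the stalk this inverse is $F$, because
$F^k=\id$ on the collar. So there is no conflict with the definition of $Q$ on
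$\Omega_0$.

Now $Q$ is a diffeomorphism of order $k$ near $A^+$. Take a small Jordan
neighborhood of $A^+$, intersect its $k$ images, and let $N^+$ be the component
that contains $A^+$. This is an invariant simply connected domain. The Riemannian
metric $\sum_{j<k}(Q^j)^*|dz|^2$ defines an invariant conformal structure on it.

Thus Lemma \ref{lem:straighten} applies to $\Omega:=\Omega_0\cup N^+$, with
$M=k$. The number $k$ and the set $K_2$ were fixed before $\Omega_0$. So all
dilatations are as close to $1$, and $\phi$ is as close to the identity, as we
wish. We set $F^+:=\phi\circ Q\circ\phi^{-1}$ and $D^+:=\phi(\tilde D)$, and we
transport $K_4$ and all other data by $\phi$.

\subsection*{Verification}

It suffices to check the required properties before applying $\phi$. We have
already established (C1) and (C2), with $q^+=k$.

For (C3), note that $Y^+\subset\M^*\cup H$, and that $H$ meets the rest of $Y^+$
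only at its crossing with $\nu_1$. Off $H$, we use the sheets over $\M^*$. On
$H$, we let $\psi_a$ be the lift that begins at $\Psi_a(x_1^+)$. Its values lie
in $\M^*$, so we can set $\psi_{wa}:=\psi_w\circ\psi_a$ on $H$, where $\psi_w$ is
the sheet over $\M^*$. Consider the part of $H$ between $x_1^+$ and the crossing.
There, by \eqref{eqn:legs}, these maps agree with the sheets that we defined
along $\lambda_1$ and its tail. In particular they match at the crossing, and we
have a system of sheets over $Y^+$.

The following points are principal.
\begin{enumerate}
\item The points of the outgoing strand of each $T_j$ alongside its tail,
 including the mark $x_j^+$.
\item The points $\Psi_a(x_1^+)$, by \eqref{eqn:legs}.
\item For each $e\in E$, a point of $\D_{\delta/4}(e)$ on the outgoing strand of
 $H$, alongside $\lambda_1$. It exists by \eqref{eqn:ramp}.
\item For each $e\in E$, the point $\Psi_{a_0}(z)$, where
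 $z\in\D_{\delta/4}(e)$ lies on the returning strand of $H$, alongside
 $\lambda_1$. This point belongs to $T_0$ by \eqref{eqn:hook}. It is principal
 because \eqref{eqn:legs} gives $\psi_w(\Psi_{a_0}(z))=\Psi_{wa_0}(z)$.
\end{enumerate}
Let $E^+$ consist of the marks, the points in (3) and (4), and a finite
$\frac14$-dense subset of the points in (1). Then (C3), (d) and (f) hold.

We turn to (C4). For $j\leq k-2$, the map $Q$ takes the germ of $\eta_j^+$ to
that of $\eta_{j+1}^+$. By its definition near $T_{k-1}$, it also takes the germ
of $\eta_{k-1}^+$ to that of $\eta_0^+$. The sets $\psi_w(Y^+)$ with $|w|\geq1$
lie in $Z\cup\psi_1(H)\cup\psi_2(H)$. The new exits and $\tau_{k-1}^+$ avoid $Z$.
The arcs $\psi_a(H)$ lie very close to $\tau_0^+$, so they could meet these
curves only on $\eta_0^+$, near $x_0^+$. Since $H\cap\Gamma_1=\{x_1^+\}$, such an
intersection point would be $\psi_a(x_1^+)\in S$, which is impossible. So (C4)
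holds.

Turning around $x_1^+$ from the left side of $\tau_1^+$, we meet the hook before
$\eta_1^+$. So the new exits lie on the right. The cyclic order of the legs at
$c$ has not changed, and hence the new configuration has the other letter.

Finally, (a) and (e) hold by construction. Property (b) holds because
$Z\subset K_1$ contains a neighborhood of $C$, and both surgeries change the map
arbitrarily little on $(C\cap K)\cup S(40)$. Property (c) holds because
$\tilde D$ contains $D$ in its interior and meets each disk $\D_{\delta/4}(e)$,
and both surgeries move $\tilde D$ and its center arbitrarily little. This proves
Proposition \ref{prop:step}. \qed

\section{Proof of the Main Theorem}\label{sec:limit}

\subsection*{The Function and its Siegel Disk}

Begin with a configuration from Lemma \ref{lem:initial} whose rotation number
$p_0/q_0$ lies in the given interval. Choose $\delta_n>0$ such that
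$\sum\delta_n$ is less than $1/2$, and less than the distance from the center of
this configuration to the boundary of its disk. We index the data of the $n$-th
configuration by $n$. To obtain the next one, we apply Proposition
\ref{prop:step} with $\delta=\delta_n$, with some $R\geq n+2+q_n^2$, and with
\[ C_0=C_1=\emptyset,\qquad C_n=\cl{\D_{n-1}(0)}\quad(n\geq2). \]
This is allowed by (e): for $n\geq2$, the exits and the arc $\tau_m$ of the
$n$-th configuration lie in $\{\re z>n-\frac12\}$.

By (b), $|F_{n+1}-F_n|<\delta_n$ on $C_{n-1}\cup S(40)$. So $F_n$ converges
locally uniformly to an entire function $f$, and $|f-L_a|\leq1$ on $S_a(40)$. A
polynomial with this property would differ from both $L_1$ and $L_2$ by constants
of modulus at most $1$, which is impossible. Hence $f$ is transcendental. We now
write $\Psi_a$ for the inverse branches of $f$. They are the limits of the
branches $\Psi_{a,n}$ of $F_n$.

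By (a), the fractions $p_n/q_n$ are distinct and converge to a number $\alpha$
with $|\alpha-p_n/q_n|\leq2/(q_nq_{n+1})$. So $\alpha$ is irrational. If $q_1$ is
large, then $\alpha$ lies in the given interval.

By (c), the disks $D_n$ increase, and their centers converge to an interior point
of $D_0$. Let $h_n\colon\D\to\operatorname{int}D_n$ be the conformal map that
sends $0$ to the center and has $h_n'(0)>0$. The disk $D_n$ omits the fixed point
of $\Psi_{1,n}$, because this point is repelling for $F_n$. These fixed points
form a bounded sequence, so $h_n'(0)$ is bounded by Koebe's theorem. By
Carath\'eodory's kernel theorem, $h_n$ converges to a conformal map $h$ from $\D$
onto $\bigcup_n\operatorname{int}D_n$. In the limit we obtain
\[ f(h(\zeta))=h(e^{2\pi i\alpha}\zeta). \]
So $f$ has an invariant Siegel disk $U$, with rotation number $\alpha$, that
contains the interior of every $D_n$.

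\subsection*{The Closure of the Disk}

\begin{lem}[Approaching the limit set]\label{lem:approach}
There is $M>0$ such that $\dist(\Psi_w(y),U)\leq M\cdot50^{-|w|}$ for all
$y\in V$ and all words $w$.
\end{lem}

\begin{proof}
By (d), we have $\dist(y,E_{n+1})\leq\dist(y,E_n)+\delta_n$. So the limit
\[ d(y):=\lim_{n\to\infty}\dist(y,E_n) \]
exists. The function $d$ is $1$-Lipschitz, and $\dist(y,U)\leq d(y)$ by (c).

By (e) and (f), there are curves in $V$ on which $d\leq2$ and which join a mark
of the first configuration to points with arbitrarily large real part. Since $V$
is a half-strip, $M:=\sup_Vd$ is finite.

Let $a\in\{1,2\}$. The letters alternate, so the $n$-th configuration has letter
$a$ for infinitely many $n$. Recall that $V$ is convex and contains $E_n$. For
these $n$, (d) and \eqref{eqn:Psi} therefore give
\[ \dist(\Psi_{a,n}(y),E_{n+1})\leq\tfrac1{50}\dist(y,E_n)+\delta_n. \]
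Thus $d(\Psi_a(y))\leq d(y)/50$ on $V$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $s\in\Sigma$ and $t\geq0$, put
\[ z(s,t):=\frac{1000}{99}+t+i\sum_{j\geq0}(3-2s_j)\,100^{-j}\in V. \]
Then $L_{s_0}(z(s,t))=z(\sigma s,100t)$. By \eqref{eqn:Psi}, the continuous maps
\[ g_n(s,t):=\Psi_{s_0\dots s_{n-1}}\bigl(z(\sigma^ns,100^nt)\bigr) \]
satisfy $|g_{n+1}-g_n|\leq50^{-n}/100$. So they converge uniformly to a
continuous map $g$ with $|g-z|\leq1/98$. In particular $g$ is proper and takes
its values in $V$. Furthermore,
\[ g(s,t)=\Psi_{s_0}(g(\sigma s,100t)). \]
This gives the functional equation, and shows that $|f'|\geq50$ on the image of
$g$. The map $g$ is injective, since the orbit of $g(s,t)$ determines $s$ and
$t$:
\[
 f^n(g(s,t))\in S_{s_n}(40)\quad\text{and}\quad
 100^{-n}\re f^n(g(s,t))\to t.
\]

By Lemma \ref{lem:approach}, the image of $g$ lies in $\cl U$. At each point of
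$U$, the derivatives of the iterates $f^n$ form a bounded sequence. At each point
of the image of $g$, they tend to infinity. Hence this image is contained in
$\partial U$.
\end{proof}

\appendix

\section{Two Facts from Plane Topology}\label{app}

\begin{lem}[Fills]\label{lem:fill}
Let $K_0$ be a compact subset of $B=\D_R(0)$, where $R\geq100$. Then
$\Fill(S\cup K_0)$ is admissible and is contained in $S\cup B$. Now let $K$ be
any admissible set.
\begin{enumerate}
\item Let $X\subset K$ be compact, and let $X_s$ be its closed $s$-neighborhood.
 Every neighborhood of $K$ contains $\Fill(K\cup X_s)$ for small $s$.
\item If a tree $T$ meets $K$ in exactly one point, then $K\cup T$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement holds because both components of $\C\setminus(S\cup B)$ are
unbounded. In (1), the closed sets $\Fill(K\cup X_s)$ decrease as $s\to0$, and
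they agree with $K$ outside a fixed disk. Any point outside $K$ is joined to
$\infty$ by a curve in $\C\setminus K$, and this curve has positive distance from
$X$. So the intersection of these sets is $K$, and the claim follows by
compactness. For (2), note that neither $K\cup\{\infty\}$ nor $T$ separates the
sphere, and that their intersection is connected. By Janiszewski's theorem, their
union does not separate the sphere either.
\end{proof}

\begin{lem}[Threading]\label{lem:thread}
Consider a configuration, a neighborhood $W$ of $A$, and $\rho>0$. Then there is
an invariant closed disk $\tilde D\subset W\cap N$ with analytic boundary that
contains $D$ in its interior. After an equivariant change of the $\tau_j$ and
$\eta_j$ within distance $\rho$ of the marks, it has the following properties.
\begin{enumerate}
\item The $\tau_j$ and $\eta_j$ meet $\tilde D$ exactly in their initial points.
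 These lie on two orbits $(\tilde x_j)$ and $(\tilde y_j)$, respectively.
\item The points $\tilde x_j$ and $\tilde y_j$ are joined by an arc of
 $\partial\tilde D$ in $\D_\rho(x_j)$. It leaves $\tilde x_j$ on the side where
 the exits lie, and these $q$ arcs are disjoint.
\item Each of the two arcs of $\partial\tilde D$ from $\tilde x_1$ to a
 neighboring point of its orbit passes within $\rho$ of every point of $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi$ be the projection from $N$ to the disk $N/F$. It is branched only at
the center. The set $\pi(A)$ is a closed disk with one tree attached. The marks
project to an endpoint $x$ of this tree, and the initial segments of the $\tau_j$
and $\eta_j$ project to two arcs that begin at $x$.

Finite graphs in the plane are tame. So $\pi(A)$ has a thin regular neighborhood
in which these two arcs form a crosscut, and whose preimage lies in $W$ and meets
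the $\tau_j$ and $\eta_j$ only over this crosscut. Take the side of the crosscut
that contains $\pi(D)$, and remove $\pi(D)$. We obtain an open annulus $G$. Its
preimage $\pi^{-1}(G)$ is connected, and its closure contains $E$.

Let $\gamma$ be the arc of the tree that joins $\pi(D)$ to $x$, and let
$\gamma_1$ be its lift ending at $x_1$. For each $e\in E$, choose a point of
$\pi^{-1}(G)\cap\D_{\rho/2}(e)$, in such a way that these points have distinct
projections. Choose equally many interior points of $\gamma_1$. Move them to the
chosen points along paths in $\pi^{-1}(G)$, keeping their projections distinct at
all times. The projected motion extends to a compactly supported isotopy of $G$,
and this isotopy lifts to $\pi^{-1}(G)$. After applying it, $\gamma$ is still an
arc across $G$, and $\gamma_1$ passes through all the chosen points.

Now take a very thin regular neighborhood of $\pi(D)\cup\gamma$. Its boundary
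follows both sides of $\gamma$, and it crosses each of the two arcs once, near
$x$. Replace this boundary by a uniformly close analytic Jordan curve, and adjust
the two arcs near $x$ so that they begin on it. The preimage $\tilde D$ of the
enclosed disk satisfies (1) and (2). Starting from $\tilde x_1$ in either
direction, $\partial\tilde D$ follows an entire side of $\gamma_1$ before it
reaches the next point of the orbit. This gives (3).
\end{proof}

\end{document}
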